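\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\BRev}{\mathrm{BRev}}
\newcommand{\Cov}{\mathrm{Cov}}

\begin{document}
\title{\bf Optimal mechanisms with one menu item,\\ for any number of items}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how to sell $n$ items to one additive buyer whose values are drawn independently from a density $f$. Beyond a few items, exact solutions are known only in special cases. We prove two groups of results, both governed by the shape of the power rate $xf'(x)/f(x)$.

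The first group says that if the power rate is convex on a half-line, then for every $n$ a single price for the grand bundle is optimal among all mechanisms, randomized ones included. This settles the lognormal, Pareto, Fr\'echet, inverse gamma and inverse Gaussian distributions, and the Weibull distributions with shape at most one. The result extends to correlated values, such as equicorrelated lognormals, and yields revenue monotonicity. Its proof rests on a correlation inequality: given their sum, such values are associated in the majorization order.

The second group says that convexity is the right condition. Under smoothness and growth assumptions, the power rate is convex if and only if bundling is optimal for every $n$ and every density proportional to $x^{\alpha}e^{-\lambda x}f(x)$ with $\alpha,\lambda>0$. If the power rate is concave on $(0,\infty)$ and $f$ is not a gamma density, bundling fails to be optimal for all large $n$.
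\end{abstract}

\section{Introduction}

A seller who knows only the distribution of her buyer's values wants to earn as much as possible from $n$ items. For $n=1$ she should post a price \citep{Myerson81}. For $n\ge2$ there is no comparable answer, even when the values are additive and independent. The optimal menu may need a continuum of lotteries \citep{DDT17}, and higher values may bring lower revenue \citep{HR15}. Computing an optimal mechanism is \#P-hard \citep{DDT14}, even for i.i.d.\ values \citep{LLW26}.

Approximation is much better understood. For i.i.d.\ values with finite mean, selling the grand bundle earns a fraction of the optimal revenue that tends to one as $n$ grows \citep{Armstrong99,BB99}. For arbitrary independent values, the better of bundling and separate sale earns a constant fraction \citep{HN17,LY13,BILW20}. These results do not identify the optimal mechanism.

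Most exact results concern two items. \citet{WT14} introduce the \emph{power rate} of a density,
\[
PR(f(x))=\frac{xf'(x)}{f(x)},
\]
and show that bounds on it, together with its constancy or monotonicity, lead to small or monotone menus. \citet{HN17} show that bundling is optimal for two i.i.d.\ items with power rate at most $-3/2$. Other two-item conditions for bundling are due to \citet{MHJ15} and \citet{HH15}.

For more items the list is short. The optimum is known for up to six i.i.d.\ uniform values on $[0,1]$ \citep{GK18} and for i.i.d.\ two-point values \citep{CMPY18}. Bundling is optimal for i.i.d.\ exponential values \citep{Gia15}. It is also optimal for i.i.d.\ uniform values on $[c,c+1]$ when $c$ is large in terms of $n$ \citep{DDT17}. The latter paper characterizes optimality of bundling by stochastic dominance relations between $n$-dimensional measures, which have to be verified case by case. \citet{HH21} show that bundling is optimal when the relative values of the smaller bundles increase stochastically with the value of the grand bundle. For an additive buyer the relative values of the items sum to one, so they must then be independent of the total. With independent continuous values, this leaves only gamma distributions with a common scale \citep{Lukacs55}. See \citet{LLW26} for a recent account of exact results.

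In this paper we solve the problem exactly, for every $n$, under a shape condition on the marginal density. To our knowledge, no nonparametric class of continuous i.i.d.\ distributions had been solved for all $n$ at once. \emph{Our conclusion is that a convex power rate makes one menu item optimal, however many items are for sale.} The results come in two parts.

\begin{itemize}
\item Part I (Section~\ref{sec:part1}). Suppose $f$ is supported on a half-line and its power rate is convex there.
\begin{enumerate}
\item For every $n$, pure bundling is optimal (Theorem~\ref{thm:main}). The class contains many standard models of willingness to pay, including the lognormal and Pareto distributions.
\item Bundling stays optimal after a common shift of the values, a common multiplicative shock with log-concave logarithm, a reweighting by any function of the total value, or a merging of items into packages (Theorem~\ref{thm:closure}).
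\item Any buyer whose total value is stochastically higher yields at least as much revenue (Corollary~\ref{cor:monotone}).
\end{enumerate}
The proof has two steps. First, bundling is optimal whenever buyers with a higher total value spread it more unevenly over the items. This step follows the approach of \citet{Armstrong96} and \citet{HH15,HH21}, with the convex order in place of first-order dominance. The two-item symmetric case of this criterion is essentially in \citet{HH15}.

The second step is the main one. We show that a convex power rate forces this growth of inequality in every dimension. For two items this is a likelihood-ratio computation. For three or more, majorization is only a partial order, and we need a correlation inequality (Lemma~\ref{lem:assoc}). The outcome is an analogue for inequality of the theorem of \citet{Efron65}, by which log-concave variables increase stochastically with their sum.

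\item Part II (Section~\ref{sec:part2}). We show that the condition is sharp in several senses.
\begin{enumerate}
\item Convexity of the power rate is unaffected when $f$ is multiplied by $x^\alpha e^{-\lambda x}$. Under smoothness and growth assumptions, it is \emph{equivalent} to optimality of bundling for all $n$ throughout this family (Theorem~\ref{thm:iff}).
\item If the power rate is concave on $(0,\infty)$ and not affine, bundling is suboptimal for all large $n$ (Corollary~\ref{cor:concave}). The gamma family is the exact boundary between the convex and concave cases.
\item Bundling also fails for large $n$ when a bounded density has bounded support, or when a light-tailed one has skewness below twice its coefficient of variation.
\end{enumerate}
The main tool is a large-deviation argument. It exhibits a two-part tariff that is rarely chosen but strictly adds to the revenue of the best bundle price.
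\end{itemize}

Thus distributions that look alike can behave differently. With lognormal values, no mechanism ever improves on a single price. With normal values truncated at zero, a deterministic mechanism does so once there are enough items.

\section{The setting}

A seller with no costs offers $n$ items to one buyer. The buyer's type is a vector $x\in\R^n_+$, and his value for a set of items is the sum of the corresponding coordinates. The type is a random vector $X$ whose distribution the seller knows. We assume $X\ne0$ almost surely.

A mechanism is a pair of Borel maps $q:\R^n_+\to[0,1]^n$ and $t:\R^n_+\to\R$, giving allocation probabilities and a payment. Requiring it to be defined on all of $\R^n_+$ loses nothing, since types outside the support can choose from the closure of the menu. The buyer's utility is $u(x)=x\cdot q(x)-t(x)$. We require \emph{individual rationality}, $u\ge0$, and \emph{incentive compatibility},
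\begin{equation}\label{eq:IC}
u(y)\ \ge\ u(x)+(y-x)\cdot q(x)\qquad\text{for all }x,y\in\R^n_+ .
\end{equation}
It follows that $u$ is convex and Lipschitz, that $q=\nabla u$ almost everywhere, and that $-u(0)\le t(x)\le\sum_i x_i$.

Write $S=\sum_iX_i$ for the total value. Let $\Rev(X)$ be the supremum of $\E\,t(X)$ over all mechanisms, and let
\[
\BRev(X)=\sup_{p\ge0}\ p\Pr[S\ge p].
\]
We say that \emph{bundling is optimal} if $\Rev(X)=\BRev(X)$. When $\E S<\infty$ the supremum over $p$ is attained, and the optimal menu then has one item apart from the option of buying nothing.

Let $\Sigma_k=\{\theta\in\R^k_+:\sum_i\theta_i=1\}$. For $\theta,\theta'\in\Sigma_k$, write $\theta\prec\theta'$ if, for each $j$, the sum of the $j$ largest coordinates of $\theta$ is at most that of $\theta'$. This is the \emph{majorization} order, and it says that $\theta'$ is the more unequal vector. In particular, $\theta\prec\theta'$ implies $\min_i\theta_i\ge\min_i\theta'_i$. A function $w$ is \emph{Schur-convex} if $\theta\prec\theta'$ implies $w(\theta)\le w(\theta')$, and \emph{Schur-concave} if $-w$ is Schur-convex. We use the standard fact that a symmetric convex function on a symmetric convex set is Schur-convex \citep[Chapter~3.C]{MOA11}.

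\section{Representing revenue as a function of utility}

We use two representations, one for each part of the paper.

The first groups types by their total value. Let $\Theta=X/S\in\Sigma_n$ be the vector of \emph{shares}. Let $(\nu_s)_{s\in I}$ be a version of the conditional law of $\Theta$ given $S=s$, where $I\subseteq(0,\infty)$ is a Borel set with $\Pr[S\in I]=1$. For a mechanism, put
\[
a(s)=\int\theta\cdot q(s\theta)\,d\nu_s(\theta)\in[0,1],\qquad
U(s)=\int u(s\theta)\,d\nu_s(\theta)\ge0 .
\]
Then
\begin{equation}\label{eq:total}
\E\,t(X)=\E\big[S\,a(S)-U(S)\big].
\end{equation}
This looks like the revenue from one item of value $S$, sold with probability $a(S)$. The pair $(a,U)$ need not be incentive compatible. However, for one item the downward constraints alone bound the revenue. This principle goes back to \citet{Moore84}, and we prove the form we need.

\begin{lemma}\label{lem:down}
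Let $a:I\to[0,1]$ and $U:I\to[0,\infty)$ satisfy
\begin{equation}\label{eq:down}
U(s')\ge U(s)+(s'-s)a(s)\qquad\text{for all }s<s'\text{ in }I.
\end{equation}
Then there is a random price $P\in[0,\infty]$ with $s\,a(s)-U(s)\le\E[P;\,P\le s]$ for every $s\in I$.
\end{lemma}

\begin{proof}
Let $A(z)=\sup\{a(r):r\in I,\ r\le z\}$, with $\sup\emptyset=0$. Fix $s\in I$. For a finite set $F\subseteq I\cap(0,s]$, define $A_F$ in the same way with $F$ in place of $I$. Let $r_1<\dots<r_k$ be the points where $A_F$ jumps, and set $r_{k+1}=s$. Adding up \eqref{eq:down} along these points and using $U\ge0$ gives
\[
U(s)\ \ge\ \sum_{j=1}^k(r_{j+1}-r_j)\,a(r_j)=\int_0^sA_F(z)\,dz .
\]
Choose an increasing sequence of sets $F$ along which $A_F(z)\to A(z)$ at every rational $z<s$. Convergence then holds at every continuity point of the monotone function $A$ in $(0,s)$. Hence $U(s)\ge\int_0^sA(z)\,dz$.

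For $y\in[0,1)$, let $p_y=\inf\{z\ge0:A(z)>y\}$. If $y<A(s)$, then $p_y\le s$. Therefore
\[
s\,a(s)-U(s)\le\int_0^s\big(A(s)-A(z)\big)\,dz=\int_0^{A(s)}p_y\,dy\le\int_{\{y:\,p_y\le s\}}p_y\,dy .
\]
Take $P=p_y$ with $y$ uniform on $[0,1)$.
\end{proof}

The second representation is the $n$-item form of the familiar integration by parts \citep{MV06,WT14}. From now on we write $g(x)=PR(f(x))$, and $Y$ denotes a single value with density $f$. Suppose $f$ is positive and continuously differentiable on $(0,\infty)$, and $\E[(1+Y)(1+|g(Y)|)]<\infty$. Then every Lipschitz function $h$ satisfies
\begin{equation}\label{eq:parts}
\E[Yh'(Y)]=-\E[(1+g(Y))\,h(Y)].
\end{equation}
Indeed, $yf(y)h(y)$ has an integrable derivative, so it has limits at $0$ and $\infty$. Both limits vanish because $fh$ is integrable. For i.i.d.\ values we have $t=x\cdot\nabla u-u$ almost everywhere, and applying \eqref{eq:parts} in each coordinate gives
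\begin{equation}\label{eq:green}
\E\,t(X)=-\E[u(X)D(X)],\qquad D(x)=n+1+\sum_{i=1}^ng(x_i).
\end{equation}

\citet{WT14} organize the two-item problem by the \emph{sign} of $D$. We use its \emph{shape} instead.

\medskip
\noindent\textbf{Condition 1.} For some $b\ge0$, the density $f$ vanishes on $[0,b]$ and is positive and continuously differentiable on $(b,\infty)$. Its power rate $g$ is convex on $(b,\infty)$.

\medskip
\noindent\textbf{Condition 2.} For some version $(\nu_s)_{s\in I}$, all $s<s'$ in $I$, and every continuous convex $w:\Sigma_n\to\R$,
\[
\int w\,d\nu_s\le\int w\,d\nu_{s'} .
\]

Condition 1 concerns one function of one variable. Condition 2 concerns the joint distribution and makes sense without independence or symmetry.

\section{Part I: optimality of bundling and revenue monotonicity}\label{sec:part1}

\begin{theorem}[\textbf{Bundling}]\label{thm:main}
Let $X_1,\dots,X_n$ be i.i.d.\ with a density satisfying Condition 1. Then $\Rev(X)=\BRev(X)$, for every $n$.
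\end{theorem}

No regularity of $f$ or of the total value is assumed, and no moment needs to be finite. We show that Condition 1 implies Condition 2, and that Condition 2 implies optimality of bundling. The second implication is the easier one.

\begin{lemma}\label{lem:criterion}
Under Condition 2, bundling is optimal.
\end{lemma}

\begin{proof}
Take any mechanism and any $s<s'$ in $I$. The function $\theta\mapsto u(s'\theta)$ is continuous and convex. By Condition 2 and then \eqref{eq:IC},
\[
U(s')\ \ge\int u(s'\theta)\,d\nu_s\ \ge\int\big[u(s\theta)+(s'-s)\,\theta\cdot q(s\theta)\big]\,d\nu_s=U(s)+(s'-s)a(s).
\]
Let $P$ be the price from Lemma~\ref{lem:down}, drawn independently of $X$. By \eqref{eq:total}, $\E\,t(X)\le\E[P;\,P\le S]\le\BRev(X)$.
\end{proof}

We turn to the correlation inequality. Fix $f$ satisfying Condition 1. Convexity of $g$ enters only through the following observation. For $0<r'\le r$, the function
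\begin{equation}\label{eq:ratio}
z\ \longmapsto\ \ln\frac{f(r'z)}{f(rz)}=-\int_{r'}^{r}g(yz)\,\frac{dy}{y}
\qquad\text{is concave on }(b/r',\infty).
\end{equation}

Our plan is to condition on the smallest share and use induction. This leaves the other shares subject to a floor, so we allow floors from the start.

\begin{definition}
A triple $(k,r,c)$ is \emph{admissible} if $k\ge1$ is an integer, $r>0$, $0\le c<1/k$ and $rc\ge b$. For such a triple, let
\[
\Sigma_{k,c}=\{\theta\in\Sigma_k:\ \min_i\theta_i>c\},
\]
and let $\nu_{k,r,c}$ be the probability measure on $\Sigma_{k,c}$ with density proportional to $\prod_{i=1}^kf(r\theta_i)$. For $k=1$ it is a point mass.
\end{definition}

The normalizing constant is positive and finite. To see finiteness, consider the region where $\theta_j$ is the largest coordinate. There $r\theta_j$ lies in the compact interval $[r/k,r]\subset(b,\infty)$, so $f(r\theta_j)$ is bounded. The product of the other factors is integrable.

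\begin{lemma}[\textbf{Association}]\label{lem:assoc}
Let $(k,r,c)$ be admissible, and let $w,w_1,w_2$ be bounded Borel Schur-convex functions on $\Sigma_{k,c}$.
\begin{enumerate}
\item[$(A_k)$] Under $\nu_{k,r,c}$, we have $\Cov(w_1,w_2)\ge0$.
\item[$(B_k)$] If $(k,r',c')$ is admissible with $r'\le r$ and $c'\ge c$, then $\int w\,d\nu_{k,r',c'}\le\int w\,d\nu_{k,r,c}$.
\end{enumerate}
\end{lemma}

Statement $(A_k)$ is association in the sense of \citet{EPW67}, with majorization as the order. Statement $(B_k)$ says that lowering the total or raising the floor makes the shares more equal.

\begin{proof}
Both statements are trivial for $k=1$. We prove them together by induction on $k$, for all admissible $r$ and $c$.

\medskip
\noindent\emph{Step 1: $(A_k)$ implies $(B_k)$.} The density $\ell$ of $\nu_{k,r',c'}$ with respect to $\nu_{k,r,c}$ vanishes outside $\Sigma_{k,c'}$. On $\Sigma_{k,c'}$ it is proportional to
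\[
\prod_{i=1}^k\frac{f(r'\theta_i)}{f(r\theta_i)} .
\]
We claim that $\ell$ is Schur-concave on $\Sigma_{k,c}$. Let $\theta\prec\theta'$. If $\theta'\notin\Sigma_{k,c'}$, then $\ell(\theta')=0\le\ell(\theta)$. Otherwise $\min_i\theta_i\ge\min_i\theta_i'>c'$, so both vectors lie in $\Sigma_{k,c'}$. On that set $\ln\ell$ is symmetric, and it is concave by \eqref{eq:ratio}. Again $\ell(\theta')\le\ell(\theta)$.

For each constant $M$, the function $\min(\ell,M)$ is bounded and Schur-concave. By $(A_k)$,
\[
\int w\min(\ell,M)\,d\nu_{k,r,c}\ \le\ \int w\,d\nu_{k,r,c}\int\min(\ell,M)\,d\nu_{k,r,c}.
\]
Letting $M\to\infty$ gives $(B_k)$.

\medskip
\noindent\emph{Step 2: $(A_{k-1})$ and $(B_{k-1})$ imply $(A_k)$.} Under $\nu_{k,r,c}$, the smallest coordinate $m\in(c,1/k)$ is almost surely unique. The measure and the functions are symmetric, so we may condition on its being the first coordinate. Write
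\[
\theta=\big(m,\,(1-m)\eta\big),\qquad\eta\in\Sigma_{k-1}.
\]
The Jacobian of this change of variables depends only on $m$. Hence the conditional law of $\eta$ given $m$ is
\[
\nu^m:=\nu_{k-1,\ r(1-m),\ m/(1-m)} .
\]
This triple is admissible, since $rm>rc\ge b$ and $m/(1-m)<1/(k-1)$.

For a bounded Borel Schur-convex $w$ on $\Sigma_{k,c}$, put
\[
w^m(\eta)=w\big(m,(1-m)\eta\big),\qquad W(m)=\int w^m\,d\nu^m .
\]
The function $w^m$ is Schur-convex on $\Sigma_{k-1,\,m/(1-m)}$. We claim that $W$ is nonincreasing.

Let $c<m<m'<1/k$ and $\eta\in\Sigma_{k-1,\,m'/(1-m')}$. In each of the vectors $(m',(1-m')\eta)$ and $(m,(1-m)\eta)$, the first coordinate is the smallest. For $j\le k-1$, the sums of their $j$ largest coordinates are therefore $1-m'$ and $1-m$ times the same positive number. Thus
\[
\big(m',(1-m')\eta\big)\prec\big(m,(1-m)\eta\big),
\]
and $w^{m'}(\eta)\le w^m(\eta)$. Moreover, passing from $\nu^m$ to $\nu^{m'}$ lowers the total and raises the floor. So $(B_{k-1})$ gives
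\[
W(m')=\int w^{m'}d\nu^{m'}\ \le\int w^{m}\,d\nu^{m'}\ \le\int w^m\,d\nu^m=W(m),
\]
which proves the claim.

Finally, by the law of total covariance,
\[
\Cov(w_1,w_2)=\E_m\big[\Cov_{\nu^m}(w_1^m,w_2^m)\big]+\Cov\big(W_1(m),W_2(m)\big).
\]
The first term is nonnegative by $(A_{k-1})$. The second is the covariance of two nonincreasing functions of one real random variable, so it is nonnegative too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The change of variables $x=s\theta$ has a Jacobian that depends only on $s$. So we may take $I=(nb,\infty)$ and $\nu_s=\nu_{n,s,b/s}$.

Let $w$ be continuous and convex on $\Sigma_n$. Averaging $w$ over all permutations of the coordinates does not change its integral under any $\nu_s$. We may thus assume that $w$ is symmetric, and hence Schur-convex. For $s<s'$ in $I$, apply $(B_n)$ with $(r,c)=(s',b/s')$ and $(r',c')=(s,b/s)$. This gives $\int w\,d\nu_s\le\int w\,d\nu_{s'}$. So Condition 2 holds, and Lemma~\ref{lem:criterion} completes the proof.
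\end{proof}

Condition 1 can be checked by inspection.\begin{corollary}
Bundling is optimal for any number of i.i.d.\ items with any of the following densities.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline
Family & Density, up to a constant & Power rate\\
\hline
Lognormal & $x^{-1}e^{-(\ln x-m)^2/(2\sigma^2)}$ & $-1-(\ln x-m)/\sigma^2$\\
Pareto, on $x>b>0$ & $x^{-\alpha-1}$ & $-\alpha-1$\\
Beta prime, Lomax & $x^{\alpha-1}(1+x)^{-\alpha-\gamma}$ & $\alpha-1-(\alpha+\gamma)x/(1+x)$\\
Weibull, $k\le1$ & $x^{k-1}e^{-x^k}$ & $k-1-kx^k$\\
Fr\'echet & $x^{-k-1}e^{-x^{-k}}$ & $-k-1+kx^{-k}$\\
Generalized inverse Gaussian & $x^{\alpha-1}e^{-\lambda x-\gamma/x}$ & $\alpha-1-\lambda x+\gamma/x$\\
\hline
\end{tabular}
\end{center}
\end{corollary}

The last row includes the gamma, inverse gamma and inverse Gaussian densities. The Pareto row includes the equal-revenue distribution. Condition 1 also survives rescaling, truncation from below, and taking products and positive powers of densities, whenever the result can be normalized.

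Since we established Condition 2, the result extends beyond i.i.d.\ values.

\begin{theorem}\label{thm:closure}
Each of the following operations preserves Condition 2, and hence optimality of bundling.
\begin{enumerate}
\item Reweighting the law of $X$ by a nonnegative function of $S$ with mean one.
\item Replacing $X$ by $WX$, where $W>0$ is independent of $X$ and $\ln W$ has a positive log-concave density on $\R$.
\item Adding the same constant $c\ge0$ to all values, if $X$ is exchangeable.
\item Partitioning the items into packages of any sizes, and treating each package as one item.
\end{enumerate}
\end{theorem}

\begin{proof}
The first operation leaves each $\nu_s$ unchanged. The fourth applies a fixed linear map to $\Theta$, and a convex function composed with a linear map is convex.

For the second, let $h$ be the density of $\ln W$. The shares are unchanged, and given $S$ they are independent of the new total $WS$. Given $WS=z$, the law of $S$ has density proportional to $h(\ln z-\ln s)$ with respect to its prior law. For $z<z'$, the ratio $h(\ln z'-\ln s)/h(\ln z-\ln s)$ is nondecreasing in $s$, by log-concavity. So this conditional law increases stochastically with $z$. The conditional mean of $w(\Theta)$ is the average under it of the nondecreasing function $s\mapsto\int w\,d\nu_s$, and is therefore nondecreasing in $z$.

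For the third, Condition 2 applied to linear functions shows that all $\nu_s$ have the same mean. By exchangeability this mean is $e=(1/n,\dots,1/n)$. When $S=s$, the new total is $s+nc$ and the new shares are $e+\gamma_s(\Theta-e)$, where $\gamma_s=s/(s+nc)$ is nondecreasing in $s$. For convex $w$, consider
\[
\int w\big(e+\gamma(\theta-e)\big)\,d\nu_s(\theta).
\]
It is nondecreasing in $s$ by Condition 2. It is convex in $\gamma\in[0,1]$ and, by Jensen's inequality, smallest at $\gamma=0$. So it is nondecreasing in $\gamma$ as well.
\end{proof}

\begin{corollary}
Suppose $(\ln X_1,\dots,\ln X_n)$ is jointly normal with a common mean, a common positive variance and a common correlation $\rho\in[0,1)$. Then bundling is optimal.
\end{corollary}

\begin{proof}
For $\rho=0$ this is Theorem~\ref{thm:main}. For $\rho>0$, the vector $X$ is an i.i.d.\ lognormal vector times an independent lognormal factor.
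\end{proof}

Revenue monotonicity fails in general \citep{HR15}, and \citet{WT14} recover it for two items under a bound on the power rates. We obtain it for any number of items.

\begin{corollary}[\textbf{Revenue monotonicity}]\label{cor:monotone}
Let $X$ be i.i.d.\ under Condition 1, or more generally let it satisfy Condition 2. Let $X'$ be any random type whose total value first-order stochastically dominates that of $X$. Then $\Rev(X')\ge\Rev(X)$.
\end{corollary}

\begin{proof}
$\Rev(X')\ge\BRev(X')\ge\BRev(X)=\Rev(X)$.
\end{proof}

\section{Part II: necessity of a convex power rate}\label{sec:part2}

For a single density and a fixed $n$, Condition 1 is not necessary, as the two-item theorem of \citet{HN17} shows. In this section we ask what is needed for bundling to remain optimal as $n$ grows. Values are i.i.d.\ throughout, and the proofs are in the appendix.

\subsection{A test based on two-part tariffs}

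We need a light-tail assumption. Write $z^+=\max(z,0)$.

\medskip
\noindent\textbf{Condition 3.} The density $f$ is positive and continuously differentiable on $(0,\infty)$, and for some $\varepsilon>0$,
\[
\E\Big[(1+|g(Y)|)\exp\big(\varepsilon Y+\varepsilon g(Y)^+\big)\Big]<\infty .
\]

Let $\mu$ and $\sigma^2$ be the mean and variance of $Y$. For $c>0$, define
\[
\beta_c=\frac{\Cov\big(Y,(Y-c)^+\big)}{\sigma^2},\qquad
\chi_c(y)=(y-c)^+-\E(Y-c)^+-\beta_c(y-\mu).
\]
Both $(y-c)^+$ and $y-(y-c)^+$ are nondecreasing and nonconstant, so $0<\beta_c<1$. The function $\chi_c$ is the residual of $(y-c)^+$ after its least-squares affine fit. Thus $\E[\chi_c(Y)h(Y)]=0$ for every affine $h$.

\begin{lemma}\label{lem:tariff}
Assume Condition 3, and suppose $\E[g(Y)\chi_c(Y)]<0$ for some $c>0$. Then $\Rev(X)>\BRev(X)$ for all sufficiently large $n$. A strictly better mechanism keeps the optimal bundle offer and adds the option of paying an entry fee and then buying any items at price $c$ each.
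\end{lemma}

\subsection{An exact characterization}

For $\alpha,\lambda>0$, let $f_{\alpha,\lambda}$ be the density proportional to $x^\alpha e^{-\lambda x}f(x)$. For integer $\alpha$, it is the seller's posterior after seeing an item used $\alpha$ times in a period of length $\lambda$, if uses arrive at a Poisson rate equal to the value. Its power rate is $g(x)+\alpha-\lambda x$.

\begin{theorem}\label{thm:iff}
Let $f$ be a positive, three times continuously differentiable density on $(0,\infty)$, with $|g(x)|\le C(1+x+|\ln x|)$ for some constant $C$. The following are equivalent.
\begin{enumerate}
\item The power rate of $f$ is convex.
\item For all $\alpha,\lambda>0$ and all $n$, bundling is optimal for $n$ i.i.d.\ items with density $f_{\alpha,\lambda}$.
\item For all $\alpha,\lambda>0$, bundling is optimal for $n$ i.i.d.\ items with density $f_{\alpha,\lambda}$ for infinitely many $n$.
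\end{enumerate}
\end{theorem}

So among such densities, Condition 1 is the weakest sufficient condition that is stable under these reweightings.

\subsection{Concave power rate, low skewness and bounded support}

The power rate is affine on $(0,\infty)$ exactly for gamma densities. The next result needs no reweighting and no growth assumption.

\begin{corollary}\label{cor:concave}
Let $f$ be a positive, continuously differentiable density on $(0,\infty)$ with a concave power rate. If $f$ is a gamma density, bundling is optimal for every $n$. Otherwise it is suboptimal for all sufficiently large $n$.
\end{corollary}

For example, for Weibull values, bundling is optimal for every $n$ if and only if the shape parameter is at most one. For a normal density truncated at zero, the power rate is $-x(x-m)/\sigma^2$, so bundling eventually fails.

There is also a test that uses only three moments. Gamma densities meet its threshold with equality.

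\begin{corollary}\label{cor:skew}
Under Condition 3, if $\E(Y-\mu)^3/\sigma^3<2\sigma/\mu$, then bundling is suboptimal for all sufficiently large $n$.
\end{corollary}

Finally, the unbounded support in Condition 1 cannot be dropped. \citet{DDT17} proved the following for uniform densities.

\begin{proposition}\label{prop:bounded}
If $f$ is bounded and has bounded support, then bundling is suboptimal for all sufficiently large $n$.
\end{proposition}

In particular, the two-item condition $g\le-3/2$ does not suffice for many items. A counterexample is the density proportional to $x^{-2}$ on $[1,2]$.

\appendix
\section{Appendix: Proofs of Section~\ref{sec:part2}}

We first record a standard fact. Suppose $Y$ has finite variance and mean $\mu>0$, and let $p_n$ be an optimal bundle price for $n$ items. Then
\begin{equation}\label{eq:price}
p_n/n\to\mu .
\end{equation}
Indeed, for $0<\eta<\mu$, the price $n(\mu-\eta)$ earns $(1-o(1))\,n(\mu-\eta)$, and $p_n$ is at least this amount. On the other side, by Chebyshev's inequality, any price $p\ge n(\mu+\eta)$ earns at most $pn\sigma^2/(p-n\mu)^2=O(1)$.

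\begin{proof}[Proof of Lemma~\ref{lem:tariff}]
Write $\phi(y)=(y-c)^+$.

\medskip
\noindent\emph{Step 1: a tilted density.} For $(\tau,\kappa)$ near $(0,0)$, let $\tilde f$ be the density proportional to $f(y)e^{\tau\phi(y)-\kappa y}$, and write $\tilde\E$ for expectation under it. By Condition 3, $\tilde\E Y$ and $\tilde\E[1+g(Y)]$ are continuously differentiable in $(\tau,\kappa)$. At the origin, their partial derivatives are the covariances with $\phi(Y)$ and with $-Y$.

Since $\sigma^2>0$, the implicit function theorem gives a function $\kappa(\tau)$ with $\kappa(0)=0$ and $\kappa'(0)=\beta_c$, along which $\tilde\E Y=\mu$. By \eqref{eq:parts} with $h=1$, we have $\E[1+g(Y)]=0$. Along the curve, the derivative of $\tilde\E[1+g(Y)]$ at $\tau=0$ is
\[
\Cov\big(g(Y),\ \phi(Y)-\beta_cY\big)=\E[g(Y)\chi_c(Y)]<0 .
\]
Recall that $0<\beta_c<1$. We can therefore fix a small $\tau$ such that
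\[
0<\kappa<\tau<\varepsilon,\qquad\tilde\E Y=\mu,\qquad\tilde\E[1+g(Y)]<0 .
\]
The ratio $\tilde f/f$ is at most a constant times $e^{\tau y}$. So by Condition 3, the function $\zeta\mapsto\tilde\E\,e^{\zeta(1+g(Y))}$ is finite for small $\zeta\ge0$ and has a negative right derivative at zero. Fix $\zeta,\gamma>0$ with $\tilde\E\,e^{\zeta(1+g(Y))}=e^{-\gamma}$. Then fix $\delta>0$ with $2\delta<\tilde\E\phi(Y)$ and $3\tau\delta<\gamma$. None of these constants depends on $n$.

\medskip
\noindent\emph{Step 2: the mechanism.} Let $p=p_n$. Offer the grand bundle at price $p$. Also offer the right to buy any items at price $c$ each, for the entry fee
\[
r=n\big(\tilde\E\phi(Y)-2\delta\big)>0 .
\]
With $V=\sum_i\phi(X_i)$, the buyer's utility is $\max(0,\,S-p,\,V-r)$. It exceeds his utility under bundling alone by
\[
v=\big(V-r-(S-p)^+\big)^+ .
\]
Apply \eqref{eq:green} to both mechanisms. The gain in revenue is $-\E[vD]$, where $D=1+\sum_i(1+g(X_i))$.

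Now let $\tilde\E$ refer to $n$ i.i.d.\ values with density $\tilde f$. Changing measure gives
\[
-\E[vD]=-C_n\,\tilde\E[LD],\qquad L=v\exp\big(-\tau(V-r)+\kappa(S-p)\big),
\]
for a constant $C_n>0$. It remains to show that $\tilde\E[LD]<0$ for large $n$.

\medskip
\noindent\emph{Step 3: the losses are exponentially small.} When $v>0$ we have $V-r=v+(S-p)^+$. Since $0<\kappa<\tau$, the exponent in $L$ is then at most $-\tau v$. Hence $0\le L\le ve^{-\tau v}\le1/\tau$ everywhere. Using $D^+\le e^{\zeta D}/\zeta$,
\[
\tilde\E[LD^+]\le\frac{\tilde\E\,e^{\zeta D}}{\tau\zeta}=\frac{e^{\zeta}}{\tau\zeta}\,e^{-\gamma n}.
\]

\noindent\emph{Step 4: the gains are larger.} By the law of large numbers under $\tilde f$ and by \eqref{eq:price}, for large $n$ the following hold together with probability at least $1/2$:
\[
|V-n\tilde\E\phi(Y)|\le\delta n/2,\qquad|S-p|\le\delta n/2,\qquad D\le-1 .
\]
On this event $V-r$ lies between $3\delta n/2$ and $5\delta n/2$. So $v\ge\delta n$, and the exponent in $L$ is at least $-3\tau\delta n$. Hence
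\[
\tilde\E[L(-D)^+]\ge\tfrac12\,\delta n\,e^{-3\tau\delta n}.
\]
Since $3\tau\delta<\gamma$, this exceeds the bound in Step 3 for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
The first statement implies the second by Theorem~\ref{thm:main}, and the second clearly implies the third. Suppose now that $g$ is not convex, so that $g''(x_0)<0$ for some $x_0>0$. We refute the third statement by taking $\lambda=\alpha/x_0$ with $\alpha$ large.

Each $f_{\alpha,\lambda}$ satisfies Condition 3. Indeed, its power rate is $O(1+x+|\ln x|)$. So for small $\varepsilon$, the integrand in Condition 3 times $x^\alpha e^{-\lambda x}$ is bounded, and $f$ is integrable.

Let $Y$ have density $f_{\alpha,\lambda}$, and put $Z_\alpha=\sqrt\alpha\,(Y/x_0-1)$. Write $y=x_0(1+z)$ and $K(z)=(1+z)e^{-z}$. The density of $Y$ is proportional to $K(z)^\alpha f(y)$. We consider two ranges of $z$.
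\begin{itemize}
\item For $|z|\le1/2$, we have $K(z)\le e^{-z^2/3}$, and $f$ is continuous and positive. Also $K(w/\sqrt\alpha)^\alpha\to e^{-w^2/2}$ for each fixed $w$. So this range has unnormalized mass of order $\alpha^{-1/2}$. On it, $Z_\alpha$ converges to a standard normal variable $Z$, and dominated convergence applies to all functions of polynomial growth in $Z_\alpha$.
\item For $|z|>1/2$, we have $K(z)\le\rho$ for a constant $\rho<1$, so $K(z)^\alpha\le\rho^{\alpha-1}K(z)$. The product of $K(z)$ with any fixed power of $1+y+|\ln y|$ is bounded, and $f$ is integrable. So this range contributes exponentially little in $\alpha$ to each expectation below.
\end{itemize}

Take $c=x_0$. Then $\chi_c(Y)=(x_0/\sqrt\alpha)\,\xi_\alpha(Z_\alpha)$, where $\xi_\alpha(Z_\alpha)$ is the residual of $Z_\alpha^+$ after its least-squares affine fit. The coefficients of the fit converge to those for $Z$, so $\xi_\alpha(w)\to(|w|-\E|Z|)/2$.

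The residual is orthogonal to affine functions. In computing its inner product with the power rate $g(y)+\alpha-\lambda y$, we may therefore replace the latter by
\[
R(y)=g(y)-g(x_0)-g'(x_0)(y-x_0).
\]
On the first range, $\alpha R(x_0(1+w/\sqrt\alpha))$ is bounded by a constant times $w^2$, and it converges to $g''(x_0)x_0^2w^2/2$. Hence
\[
\alpha\,\E\big[R(Y)\,\xi_\alpha(Z_\alpha)\big]\ \longrightarrow\ \frac{g''(x_0)x_0^2}{4}\,\Cov(Z^2,|Z|)=\frac{g''(x_0)x_0^2}{4}\sqrt{\frac2\pi}\ <\ 0 .
\]
For large $\alpha$, Lemma~\ref{lem:tariff} thus applies to $f_{\alpha,\lambda}$, and bundling is optimal for only finitely many $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:concave}]
The gamma case follows from Theorem~\ref{thm:main}. Let $g$ be concave and not affine.

We first verify Condition 3. If $g$ were nondecreasing, $\ln(xf(x))$ would be a convex function of $\ln x$ on all of $\R$, and $f$ could not be integrable. So $g$ has a supporting line of negative slope, say $g(x)\le M-\lambda x$ with $\lambda>0$. In particular $g^+$ is bounded, and $f(x)=O(x^Me^{-\lambda x})$ as $x\to\infty$.

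Next, $g(0+)\ge-1$, since otherwise $xf(x)$ would be bounded away from zero near the origin. So $g$ is bounded near the origin.

Finally, let $0<\varepsilon<\lambda$. The positive function $xe^{\varepsilon x}f(x)$ has derivative $(1+\varepsilon x+g(x))e^{\varepsilon x}f(x)$. This derivative is eventually negative, and hence integrable at infinity. It follows that $|g(x)|e^{\varepsilon x}f(x)$ is integrable, so Condition 3 holds.

Now fix any $c>0$. The function $\chi_c$ is piecewise linear, with slope $-\beta_c<0$ up to $c$ and slope $1-\beta_c>0$ afterwards. It is orthogonal to all affine functions, so it changes sign at least twice. Thus it has zeros $0<y_1<y_2$, is negative between them, and is positive outside.

Let $h$ be the affine function that agrees with $g$ at $y_1$ and $y_2$. By concavity, $g-h$ is nonnegative between these points and nonpositive outside, and it is not identically zero. Hence
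\[
\E[g(Y)\chi_c(Y)]=\E\big[(g(Y)-h(Y))\chi_c(Y)\big]<0,
\]
and Lemma~\ref{lem:tariff} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:skew}]
By \eqref{eq:parts} and $\E\chi_c(Y)=0$,
\[
\E[g(Y)\chi_c(Y)]=-\E[Y\chi_c'(Y)]=\mu\beta_c-\E[Y;\,Y>c].
\]
Let $m_3=\E(Y-\mu)^3$, so that $\Cov(Y,Y^2)=m_3+2\mu\sigma^2$. Integrating over $c\in(0,\infty)$ gives
\[
\int_0^\infty\E[g(Y)\chi_c(Y)]\,dc=\frac{\mu\,\Cov(Y,Y^2)}{2\sigma^2}-\E Y^2=\frac{\mu m_3}{2\sigma^2}-\sigma^2 .
\]
This is negative by hypothesis. So the integrand is negative for some $c$, and Lemma~\ref{lem:tariff} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Let $y_-<y_+$ be the smallest and largest points of the support, and let $f\le M$. Put $p=p_n$ and $T=X_2+\dots+X_n$. The density of $T$ is also at most $M$. Since $\mu>y_-$, \eqref{eq:price} gives $p-y_+>(n-1)y_-$ for large $n$. For such $n$, we have $\rho:=\Pr[T<p-y_+]>0$.

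Add to the bundle offer the option of buying item 1 alone at a price $r\in(0,y_+)$. Types with $X_1>r$ and $T<p-y_+$ used to buy nothing and now pay $r$. A type who switches away from the bundle must have $X_1\ge r$ and $p-y_+\le T\le p-r$, and the seller loses at most $p$ on him. Revenue therefore changes by at least
\[
\Pr[X_1>r]\,\big(r\rho-pM(y_+-r)\big),
\]
which is positive when $r$ is close enough to $y_+$.
\end{proof}

\end{document}
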